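# Absence of interface states in a three-dimensional fluid with Kac or hard-core repulsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a continuum mixture of two species of particles in $\mathbb R^3$, with a finite range repulsion between unlike particles. We treat general repulsions, including the Widom–Rowlinson hard core, at large activity, and Kac potentials of long but finite range throughout the mean field coexistence region. The mesoscopic free energy functional has planar fronts joining the two phases. We prove that the particle system has no corresponding states: every Gibbs state is a mixture of the two pure phases. For arbitrary boundary conditions on a cube of side $L$, the density profile has slope at most $C/\sqrt{\log L}$ away from the walls. In a gravitational field $g$, an interface has width at least $c\sqrt{\log(1/g)}$. These are the orders predicted by capillary wave theory. The proof is a Mermin–Wagner argument in which the volume term cancels because a fluid has no shear modulus.

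Mathematics Subject Classification Numbers: 82B21, 82B24, 82B26, 60G55

## 1 Introduction

### 1.1 The free energy functional

Let $J\ge0$ be an even Lipschitz function on $\mathbb R^3$ with $J(0)>0$, $\int J=1$, and $J(x)=0$ for $|x|>1$. Throughout, $|x|$ is the maximum norm. For $\lambda>0$ put $s(r)=r\log(r/\lambda)-r$, and consider
$$
\mathcal F(\rho_+,\rho_-)=\int\big[s(\rho_+)+s(\rho_-)\big]\,dx+\iint J(x-y)\rho_+(x)\rho_-(y)\,dx\,dy .
$$
This is the Gates–Lebowitz–Penrose functional for a binary fluid [9]. Up to an additive constant, it equals
$$
\iint J(x-y)\,W(\rho_+(x),\rho_-(y))\,dx\,dy ,
$$
where $W(a,b)$ is $s(a)+s(b)+ab$ minus its minimum value. For $\lambda>e$ the function $W$ has two zeros, $(\rho_1,\rho_2)$ and $(\rho_2,\rho_1)$, with $\rho_1>\rho_2$. They represent two coexisting phases.

In the mesoscopic theory, the phases are joined by a planar front, unique up to translation [10, 20]. Carlen, Carvalho, Esposito, Lebowitz and Marra [11] build their droplets by bending such a front into a sphere. Their motivation is that near minimizers describe typical microscopic configurations, in the limit in which the range of the interaction tends to infinity and the container stays a fixed multiple of that range.

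We ask what remains of the front when the range is fixed and the container grows. Does a fluid have an equilibrium state with an interface in it?

### 1.2 The particle system

A configuration $\omega=(\omega^+,\omega^-)$ is a pair of locally finite subsets of $\mathbb R^3$. Like particles do not interact. Unlike particles interact through an even potential $U:\mathbb R^3\to[0,\infty]$ that vanishes for $|x|>1$.

For a bounded set $\Lambda$ and a configuration $\xi$ outside it, the measure $\mu_\Lambda^\xi$ is defined as follows. Take two independent Poisson processes of intensity $z$ in $\Lambda$, and weight them by $\exp(-\sum U(x-y))$. The sum runs over unlike pairs with at least one member in $\Lambda$. A measure is *Gibbs in $\Lambda$* if these are its conditional laws given the configuration outside $\Lambda$. It is a *Gibbs state* if this holds for every bounded $\Lambda$.

We work in either of two regimes.

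**(A)** $U$ is bounded below by a positive constant near the origin, $p=1-e^{-U}$ has bounded variation, and $z\ge z_0(U)$.

**(B)** $U=\varepsilon J$ and $z=\lambda/\varepsilon$, where $\lambda>e$ and $0<\varepsilon\le\varepsilon_0(J,\lambda)$.

Regime (A) includes the hard-core model of Widom and Rowlinson [26]. There, the marginal of $\omega^+$ is their one-component fluid, and the two phases are its liquid and its vapor. Regime (B) is the Kac potential $\gamma^3J(\gamma x)$, with $\varepsilon=\gamma^3$ and lengths measured in units of $\gamma^{-1}$. The condition $\lambda>e$ covers every temperature below the mean field critical one.

Phase coexistence at large activity goes back to Ruelle [22] and Lebowitz and Lieb [17]. For lattice systems much is also known about interfaces. The planar Ising model has only the two pure phases and their mixtures [1, 15]. In three dimensions, rigid interfaces give further Gibbs states, both for the Ising model [12] and for the lattice Widom–Rowlinson model [6]. Tilted Ising interfaces at low temperature have recently been shown to have Gaussian free field fluctuations [16].

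For a three-dimensional fluid, capillary wave theory predicts that no interface is rigid [7, 24, 25]. This prediction starts from an effective model for the height of the interface. The rigorous results on translation invariance for particle systems [14, 21] are two-dimensional. We know of no previous proof of the prediction for a three-dimensional particle system, even for flat boundary conditions. We prove it here in both regimes, for all boundary conditions.

Section 2 explains the argument and states the theorems. Section 3 proves a contour bound, and Section 4 uses it to separate bulk from surface. Section 5 contains the main estimate, and Section 6 the proofs of the theorems. The last section describes what remains open.

## 2 The heuristic analysis

### 2.1 The cost of a shift

Displacing a planar front by $u(x_1,x_2)$ costs about $\frac S2\int|\nabla u|^2$, where $S$ is the surface tension. A two-dimensional Gaussian field with this energy has variance of order $\log L$ in a square of side $L$. So the interface should wander over distances of order $\sqrt{\log L}$.

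Write $\Lambda_n=[-n,n)^3$. The method of Mermin and Wagner [19] would translate the particles in $\Lambda_n$ by a small vector $a$, and let the displacement decrease to zero across $\Lambda_{3n}\setminus\Lambda_n$. The strain is $|a|/n$, so the cost is of order $|a|^2n^{-2}n^3$. This is too large, and for a crystal it should not be improvable.

In a fluid, one should be able to move the interface alone and let the bulk relax. The interface has area of order $n^2$, so the cost should be of order $|a|^2$ on every scale. Spreading the shift over $\log L$ scales then costs $|a|^2/\log L$. An area bound plays a similar role in the work of Ambrosio and Cabré [2] on De Giorgi's conjecture.

To let the bulk relax, we take a conditional expectation. The cost of the shift is the second moment of a force $\Phi$. If $\mathcal G$ is a $\sigma$-field that records the interface, then
$$
\mu\big(\mu(\Phi\mid\mathcal G)^2\big)=\mu(\Phi^2)-\mu\big(\operatorname{Var}(\Phi\mid\mathcal G)\big).\tag{2.1}
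$$
Both terms on the right are sums of local contributions, and both are of order $n$. Their difference is a version of the stress fluctuation formula for elastic constants [23]. We show that the local contributions cancel in each pure phase, so that only the interface contributes. We never need to describe the interface as a graph, or to differentiate its weight.

### 2.2 Statements of the theorems on the Gibbs states

Assume (A) or (B). Constants may depend on $U$ and $z$, but not on boundary conditions. Let $\theta_a$ translate all particles by $a$.

**2.1 THEOREM.** *There are two distinct translation invariant Gibbs states $\mu^+$ and $\mu^-$, interchanged by exchanging the species. Every Gibbs state on $\mathbb R^3$ equals $\alpha\mu^++(1-\alpha)\mu^-$ for some $\alpha\in[0,1]$.*

The theorem rests on a finite volume estimate.

**2.2 THEOREM.** *There is a constant $C$ with the following property. Let $m\ge1$ and $L\ge Cm$, and let $\mu$ be Gibbs in $\Lambda_L$. If $F$ is bounded and depends only on the configuration in $\Lambda_m$, then for $|a|\le m$,*
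$$
|\mu(F\circ\theta_a)-\mu(F)|\le\frac{C\,|a|\,\|F\|_\infty}{\sqrt{\log(L/m)}} .
$$

Define
$$
c_\pm(x)=z\exp\Big(-\sum_{y\in\omega^\mp}U(x-y)\Big).
$$
The mean density of $+$ particles at $x$ is $\varrho(x)=\mu(c_+(x))$.

**2.3 THEOREM.** *(i) If $L$ is large and $\mu$ is Gibbs in $\Lambda_L$, then for $x,y\in\Lambda_{L/2}$,*
$$
|\varrho(x)-\varrho(y)|\le \frac{C|x-y|}{\sqrt{\log L}} .
$$
*(ii) Give the $+$ particles activity $ze^{-gx_3}$, with $g>0$ small. In any Gibbs state of this system, their mean density satisfies*
$$
|\varrho(x)-\varrho(y)|\le \frac{C(1+|x-y|)}{\sqrt{\log(1/g)}}\qquad\text{for }|x_3|,|y_3|\le g^{-1/5}.
$$

Thus, in these regions, a change of the density by a fixed amount takes a distance at least $c\sqrt{\log L}$, respectively $c\sqrt{\log(1/g)}$.

## 3 The contour bound

The estimates of this section adapt those of Ruelle [22] and those for Kac models in [5, 8, 20]. We prove the form that we need.

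Block $j\in\mathbb Z^3$ is the cube $j+[0,1)^3$. Blocks $j,k$ are adjacent if $|j-k|=1$, and connectedness refers to this relation. Particles in distinct non-adjacent blocks do not interact. For a set $A$ of blocks, $|A|$ is its cardinality, $A^{(r)}$ is the set of blocks within distance $r$ of $A$, and $\partial A=A^{(1)}\setminus A$.

We use three standard facts.

**(F1)** If $\mu$ is Gibbs in $\Lambda$, then for $\psi\ge0$,
$$
\mu\Big(\sum_{x\in\omega^\pm\cap\Lambda}\psi(x,\omega\setminus x)\Big)=\int_\Lambda\mu\big(c_\pm(x)\psi(x,\omega)\big)\,dx .
$$
Since $c_\pm\le z$, particle numbers are dominated by Poisson variables, uniformly in the boundary condition. Given the configuration outside $A\subset\Lambda$, the set $A$ is empty with probability at least $e^{-2z|A|}$.

**(F2)** Call a function increasing if it does not decrease when a $+$ particle is added or a $-$ particle is removed. Square integrable increasing functions are positively correlated under every $\mu_\Lambda^\xi$. This is the FKG inequality for the mixture [18].

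**(F3)** If $A$ is finite and both $A$ and $A^c$ are connected, then $\partial A$ and $\partial(A^c)$ are connected [13, Appendix B.15].

### 3.1 Labels and contours

A *labelling* assigns $+$, $-$ or $0$ to the configuration in a block, by the same rule for all blocks. Our labellings change sign when the species are exchanged. They give $0$ to the empty block, and to any block with more than a fixed number of particles.

Given an integer $K$, a block is *correct* if all blocks within distance $K$ of it have the same nonzero label. A *contour* $\Gamma$ is a finite component of the set of incorrect blocks, together with the labels on it. Let $E_\Gamma$ be the event that the labels on $\Gamma$ are the prescribed ones. The *hull* $\widehat\Gamma$ is the union of $\Gamma$ and the finite components of its complement. At most $e^{C_0m}$ contours have $m$ blocks and a given block in their hull.

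We shall use three labellings $\sigma^1,\sigma^2,\sigma^3$, such that $\sigma^{i+1}=\pm$ implies $\sigma^i=\pm$. Call $(V,\xi)$ an *$i$-plus domain* if $V$ is finite, $V^c$ is connected, and every block of $V^c$ has $\sigma^i=+$ in $\xi$. The blocks of $V^c$ are called *frozen*. Minus domains are defined in the same way.

**3.1 LEMMA.** *There are such labellings, with $\sigma^3$ not identically zero, and positive constants $K,c_0,w_+,w_-$ and $\kappa<1$, for which the following hold. The constants stay fixed as $z\to\infty$ in (A) or $\varepsilon\to0$ in (B).*

*(P) Let $i\in\{1,2\}$, let $(V,\xi)$ be an $(i+1)$-plus domain, and let $\Gamma$ be a contour for $\sigma^i$. For every $\omega$ that agrees with $\xi$ off $V$,*
$$
\mu^\omega_{V\cap\widehat\Gamma}(E_\Gamma)\le e^{-c_0z|\Gamma|}.
$$

*(C) One can write $c_\pm(x)=c'_\pm(x)+c''_\pm(x)$, where $|c''_\pm|\le z$, and $c''_\pm(x)=0$ if the block of $x$ and all its neighbors have $\sigma^1=+$. The function $c'_\pm(x)$ depends only on $\omega^\mp$. Adding a particle at $y$ changes it by at most $a_\pm(x-y)$, where $a_\pm$ vanishes for $|x-y|>1$ and $\int a_\pm\le\kappa w_\pm/w_\mp$.*

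We first describe how a contour is erased. We may assume that $E_\Gamma$ has positive probability.

Let $X$ be the set of blocks of $\Gamma$ whose $3\times3\times3$ neighborhood does not carry a single nonzero label. Then $\Gamma=X^{(K-1)}$, so $|X|\ge(2K)^{-3}|\Gamma|$. Each such neighborhood contains a block labelled $0$, or two adjacent blocks with opposite labels.

Give each block of $\Gamma\setminus X$ its label as a *sign*. By (F3), the blocks of $\Gamma$ adjacent to a given component of $\Gamma^c$ all have the same label. Give that sign to the whole component. Adjacent blocks outside $X$ then have equal signs.

The frozen set is connected, infinite and labelled $+$. Hence it does not meet a finite component of sign $-$. If the infinite component has sign $-$, the frozen set does not meet $\widehat\Gamma$ at all. By symmetry, we may therefore assume that the infinite component has sign $+$.

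For $1\le r\le K-1$ put $D_r=X^{(r)}\cap V$. Fix $r\le K-2$, write $D=D_r$, and let $R$ be the set of blocks of sign $-$ outside $X^{(r)}$. Then $R\subset V\cap\widehat\Gamma$ and $\partial R\subset D$.

For a configuration $\eta$ outside $D$, let $\tilde\eta$ be obtained by exchanging the species in $R$. This involution preserves the Gibbs weight outside $D$. If $\eta$ is compatible with $E_\Gamma$, every block of $\partial D$ has label $+$ in $\tilde\eta$. For an event $\mathcal A\subset E_\Gamma$ we obtain
$$
\mu^\omega_{V\cap\widehat\Gamma}(\mathcal A)\le\sup_\eta\frac{Z_D^\eta(\mathcal A)}{Z_D^{\tilde\eta}} .\tag{3.1}
$$
Here $Z_D^\eta$ is the partition function, with the factor $z^n/n!$ for $n$ particles of each species, and $Z_D^\eta(\mathcal A)$ is its restriction to $\mathcal A$.

### 3.2 Large activity

**Proof of Lemma 3.1 in regime (A):** Divide the blocks into equal cubic cells, so small that $U\ge u>0$ for points in equal or adjacent cells. Take $u$ finite, and let $v$ be $z$ times the volume of a cell.

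A cell has type $+$ if it contains no $-$ particle and between $v/2$ and $2v$ particles of species $+$. Type $-$ is defined symmetrically, and all other cells have type $0$. A block has label $\pm$ if all its cells have type $\pm$. Use this rule for all three labellings, with $K=3$ and $r=1$.

A cell with occupation numbers $n_\pm$ has weight at most
$$
\frac{v^{n_++n_-}}{n_+!\,n_-!}\,e^{-un_+n_-}.
$$
Type $+$ has total weight at most $e^v$, as does type $-$. Type $0$ has total weight at most $e^{v-cv}$. To see this, fix a small $\delta>0$ and distinguish three cases.

- If one species is absent, use the tails of the Poisson law.
- If both numbers are below $\delta v$, the total is at most $e^{v/2}$.
- If both are positive and one is at least $\delta v$, the total is at most $2e^v(\exp(ve^{-u\delta v})-1)$.

Adjacent cells of opposite types contribute a further factor $e^{-uv^2/4}$. Dropping all other interactions gives $Z_D^\eta(E_\Gamma)\le e^{z|D|-cz|X|}$. Using only $+$ particles gives $Z_D^{\tilde\eta}\ge e^{z|D|}$. Now (3.1) proves (P).

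For (C), take $c'_+=z$, $c'_-=\min(c_-,ze^{-uv/2})$, $w_\pm=1$ and $\kappa=1/2$. ∎

### 3.3 Kac potentials

We first check the assertions about $W$. Its critical points solve $a=\lambda e^{-b}$ and $b=\lambda e^{-a}$. For $\lambda>e$, the symmetric solution has $a>1$ and is a saddle. If $t=a-b>0$, then
$$
a=\frac t{1-e^{-t}},\qquad b=\frac t{e^t-1},\qquad ab<1,\qquad \frac{d\log\lambda}{dt}=\frac{1-ab}t>0 .
$$
As $t$ runs from $0$ to $\infty$, $\lambda$ runs from $e$ to $\infty$. So there are exactly two minima. They are nondegenerate, and $\rho_1\rho_2<1$. With $I(a|\rho)=a\log(a/\rho)-a+\rho$,
$$
W(a,b)=I(a|\rho_1)+I(b|\rho_2)+(a-\rho_1)(b-\rho_2).\tag{3.2}
$$

**Proof of Lemma 3.1 in regime (B):** Divide the blocks into cells of small side $\ell$. Let $\rho_\pm(x)$ be $\varepsilon\ell^{-3}$ times the number of $\pm$ particles in the cell of $x$. Put
$$
e_j^+=\int_j\big[I(\rho_+|\rho_1)+I(\rho_-|\rho_2)\big],
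$$
define $e_j^-$ by exchanging the species, and let $e_j=\min(e_j^+,e_j^-)$. Set $\sigma^i_j=\pm$ if $e_j^\pm\le\zeta_i$, and $\sigma^i_j=0$ otherwise. The small numbers $\zeta_1>\zeta_2>\zeta_3$ are chosen below. In this proof, $c$ and $C$ depend only on $J$ and $\lambda$.

Let $J_\ell(x,y)$ be the infimum of $J(x'-y')$ over the cells of $x$ and $y$. Then $0\le J-J_\ell\le C\ell$, and $\int J_\ell(x,y)\,dy=1-\vartheta$ with a constant $\vartheta\in[0,C\ell]$. Write $\iint^*$ for the integral over pairs with at least one point in $D$, and set
$$
\mathcal E(\rho)=\iint^*J_\ell(x,y)\,W(\rho_+(x),\rho_-(y)) .
$$

*The energy of a contour.* Let $m(a)=\min_kI(a|\rho_k)$, and let $\alpha(a)$ be a minimizing index. Nondegeneracy of the minima and growth at infinity give
$$
W(a,b)\ge c\big[m(a)+m(b)+\mathbf 1\{\alpha(a)=\alpha(b)\}\big].
$$
Split a block $j$ into a fixed number of subcubes, so that $J_\ell\ge c$ on pairs of equal or adjacent subcubes. Suppose the integral of the indicator over these pairs is a small number $\delta$. Passing from each subcube to its neighbors shows that $(\alpha(\rho_+),\alpha(\rho_-))$ takes just one of the values $(1,2)$, $(2,1)$ off a set of volume $C\delta$.

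Since $I(a|\rho_k)\le C(1+m(a))$, the pairs inside $j$ contribute at least $ce_j$ to $\mathcal E$. If $\delta$ is not small, the same conclusion is immediate. Also, for small $\zeta_1$, adjacent blocks with opposite labels contribute at least $c$. Hence, on $E_\Gamma$,
$$
\mathcal E(\rho)\ge c_1A_r,\qquad A_r:=\zeta_i|X|+\sum_{j\in D_r}e_j ,\tag{3.3}
$$
where $c_1\in(0,1]$ depends only on $J$ and $\lambda$.

*The partition functions.* Since $n!\ge(n/e)^n$, the weight of given occupation numbers in $D$ is at most $e^{-\mathcal H(\rho)/\varepsilon}$, where
$$
\begin{aligned}
\mathcal H(\rho)&=\int_D[s(\rho_+)+s(\rho_-)]+\iint^*J_\ell\,\rho_+(x)\rho_-(y)\\
&=\mathcal E(\rho)+\vartheta\int_D[s(\rho_+)+s(\rho_-)]+B(\eta).
\end{aligned}
$$
The term $B(\eta)$ depends on $\eta$ only through $s(\rho_+)+s(\rho_-)$ outside $D$. Thus $B(\tilde\eta)=B(\eta)$. The middle term is at least $-C\ell|D|$.

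For the denominator in (3.1), use Jensen's inequality with Poisson trial intensities $\rho_1/\varepsilon$ and $\rho_2/\varepsilon$. The blocks of $\partial D$ have label $+$ in $\tilde\eta$, so their densities have bounded integrals. By (3.2),
$$
\varepsilon\log Z_D^{\tilde\eta}\ge-\sum_{j\in\partial D}e_j-B(\eta)-C\ell|\Gamma| .
$$
Therefore
$$
\frac{Z_D^\eta(\mathcal A)}{Z_D^{\tilde\eta}}\le\sum_\rho\exp\Big(-\frac1\varepsilon\Big[\mathcal E(\rho)-\sum_{j\in\partial D}e_j-C\ell|\Gamma|\Big]\Big),\tag{3.4}
$$
where the sum is over the occupation numbers in $D$ allowed by $\mathcal A$.

*The choice of $r$.* Choose $K\ge3$ with $(1+c_1/4)^{K-2}>1+(2K)^3$. On $E_\Gamma$,
$$
A_{K-1}-A_1\le\zeta_i|\Gamma|\le(2K)^3A_1 .
$$
So $E_\Gamma$ is the union, over $1\le r\le K-2$, of its subevents $\mathcal A_r$ on which $A_{r+1}-A_r\le c_1A_r/4$.

On $\mathcal A_r$, the sum over $\partial D_r$ in (3.4) is at most $c_1A_r/4+\zeta_{i+1}|\Gamma|$. The second term accounts for the frozen blocks. Take $\zeta_{i+1}=c_1\zeta_i/(8(2K)^3)$, and then $\ell$ small. By (3.3), the bracket in (3.4) is at least
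$$
\tfrac12\mathcal E(\rho)+\tfrac12\zeta_{i+1}|\Gamma| .
$$
Since $m(a)\ge a-C$, we have $\sum_\rho e^{-\mathcal E(\rho)/2\varepsilon}\le(C/\varepsilon)^{2\ell^{-3}|\Gamma|}$. This proves (P) for small $\varepsilon$. Rounding the occupation numbers $\rho_k\ell^3/\varepsilon$ gives a block with $\sigma^3=+$.

*Proof of (C).* Choose $\delta\in(0,\rho_2)$ with $\kappa:=e^\delta\sqrt{\rho_1\rho_2}<1$. In the formula for $c_+$, replace $\sum_{y\in\omega^-}U(x-y)$ by the nearest point of $[\rho_2-\delta,\rho_2+\delta]$. Call the result $c'_+$, and define $c'_-$ in the same way with $\rho_1$.

If $\zeta_1$ and $\ell$ are small, the replacement has no effect when the surrounding blocks have label $+$. We may take $a_+=e^\delta\rho_1J$, $a_-=e^\delta\rho_2J$, $w_+=\sqrt{\rho_1}$ and $w_-=\sqrt{\rho_2}$. ∎

## 4 The decomposition into bulk and surface

### 4.1 The bulk phases

We need decay of correlations up to the boundary of an irregular domain. Positive correlations reduce this to a linear inequality for the covariance of the densities.

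**4.1 LEMMA.** *There are distinct $\mathbb Z^3$-invariant Gibbs states $\mu^\pm$, interchanged by exchanging the species, with the following property. Let $(V,\xi)$ be a $2$-plus domain and $\nu=\mu_V^\xi$. Let $F,F'$ be bounded by $1$ and depend on sets of blocks $A,A'$. Then*
$$
|\operatorname{Cov}_\nu(F,F')|\le C|A||A'|\,e^{-c\operatorname{dist}(A,A')},\tag{4.1}
$$
$$
|\nu(F)-\mu^+(F)|\le C|A|\,e^{-c\operatorname{dist}(A,V^c)} .\tag{4.2}
$$
*The bound (4.1) also holds for $\mu^\pm$.*

**Proof:** Let $M_A$ be the number of $+$ particles minus the number of $-$ particles in $A$. Fix a block $Y\subset V$, and put $\mathcal L(F)=\operatorname{Cov}_\nu(F,M_Y)$.

By (F1) and (F2), the measures $\pm\mathcal L(\omega^\pm(dx))$ have bounded nonnegative densities $u_\pm$, which vanish off $V$. For $x\in V\setminus Y$,
$$
u_\pm(x)=\pm\mathcal L(c_\pm(x)).
$$
Suppose that adding a $\pm$ particle at $y$ changes $F$ by at most $b_\pm(y)$. Then $\omega^+(b_+)-\omega^-(b_-)\pm F$ are increasing, so
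$$
|\mathcal L(F)|\le\int(b_+u_++b_-u_-).\tag{4.3}
$$
We apply this to the decomposition (C).

If $c''_\pm(x)\ne0$, take the first block with $\sigma^1\ne+$ among the $27$ blocks around $x$, in a fixed order. Take its component in $\{\sigma^1\ne+\}$, which is finite, and fill in the holes. By (F3), the boundary of the resulting set lies in a single $\sigma^1$-contour $\Gamma(x)$, whose hull contains $x$. The event $\{\Gamma(x)=\Gamma\}$ implies $E_\Gamma$ and depends only on $\widehat\Gamma^{(K+1)}$. Write
$$
c''_\pm(x)=\sum_\Gamma F_\Gamma,\qquad F_\Gamma=c''_\pm(x)\mathbf 1\{\Gamma(x)=\Gamma\}.
$$

If $Y\not\subset\widehat\Gamma$, we may replace $F_\Gamma$ in $\mathcal L(F_\Gamma)$ by $\mu^\omega_{V\cap\widehat\Gamma}(F_\Gamma)$. By (P), this function is bounded by $ze^{-c_0z|\Gamma|}$. Hence (4.3) gives
$$
|\mathcal L(F_\Gamma)|\le2ze^{-c_0z|\Gamma|}\int_{\widehat\Gamma^{(K+1)}}(u_++u_-).
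$$
If $Y\subset\widehat\Gamma$, then (P) and the Schwarz inequality give $|\mathcal L(F_\Gamma)|\le Ce^{-c_0z|\Gamma|/2}$. In this case $|\Gamma|\ge d(x)$, the distance from the block of $x$ to $Y$.

Choose $\beta>0$ with $\kappa e^\beta<1$, and set
$$
\|u\|=\max_\pm\sup_xe^{\beta d(x)}u_\pm(x)/w_\pm .
$$
This is finite because $V$ is finite. Summing the preceding bounds gives
$$
\|u\|\le\Big(\kappa e^\beta+C_1z\sum_{m\ge1}m^3e^{(C_0+\beta-c_0z)m}\Big)\|u\|+C,
$$
with $C_1$ independent of $z$. The factor in parentheses is less than $1$ for large $z$. Thus $\operatorname{Cov}_\nu(M_j,M_k)\le Ce^{-\beta|j-k|}$ for all blocks $j,k$.

The functions $2M_A\pm F$ and $2M_{A'}\pm F'$ are increasing. So
$$
|\operatorname{Cov}_\nu(F,F')|\le4\operatorname{Cov}_\nu(M_A,M_{A'}),
$$
which proves (4.1).

Next, take a block $k\subset V\setminus A$ adjacent to $V^c$, and freeze it in a configuration with $\sigma^2=+$. The result is again a $2$-plus domain. On the configurations in $V\setminus k$, the new measure has density $h/\nu(h)$ with respect to $\nu$. Here $h$ is the Boltzmann factor between the frozen block and $V\setminus k$, divided by the partition function of block $k$.

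The function $h$ lies in $[0,1]$ and depends only on the neighbors of $k$. By (F1), $\nu(h)\ge c$. By (4.1), freezing $k$ changes the expectation of $F$ by at most $C\sum_{j\in A}e^{-c|j-k|}$.

Start from any $2$-plus domain containing $V^{(1)}$. We can reach $(V,\xi)$ by freezing one block at a time, keeping the frozen set connected. The total change is at most the right side of (4.2). Hence the measures of $2$-plus domains converge, locally in total variation, to a single limit $\mu^+$ as the domains increase to $\mathbb Z^3$.

The limit is a $\mathbb Z^3$-invariant Gibbs state and satisfies (4.1) and (4.2). By (P) and the construction of $\Gamma(x)$, it has $\mu^+(\sigma^1_0=+)>1/2$. So it differs from its image $\mu^-$ under exchange of the species. ∎

Both bounds extend, with other constants, to functions of a bounded number of blocks that grow at most quadratically in the particle numbers. To see this, truncate the particle numbers at the distance appearing in the bound, and use (F1).

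### 4.2 The surface region

The next lemma says that any boundary condition disturbs the pure phases only on a set whose expected volume is of the order of the boundary area.

**4.2 LEMMA.** *Let $Q$ be a finite set of blocks with connected complement, and let $\mu$ be Gibbs in $Q$. There is a random set of blocks $G\supset Q^c$, determined by the labels $\sigma^2$ in $Q$, with the following properties.*

*(i) Let $\mathcal G$ be generated by $G$ and the configuration in $G$. Given $\mathcal G$, the configurations in the components of $G^c$ are independent. Each has the law of a $2$-plus or a $2$-minus domain.*

*(ii) $\mu(|G\cap Q|)\le C|\partial Q|$.*

**Proof:** Use the labels $\sigma^2$ in $Q$, and the label $0$ outside $Q$. Let $\Sigma$ be the infinite component of the incorrect blocks, and put $G=\Sigma^{(K+1)}$.

The event $\{\Sigma=\Sigma_0\}$ depends only on the labels in $\Sigma_0^{(K+1)}$. So, given $\mathcal G$, the law in $G^c$ is the Gibbs measure with the revealed boundary condition.

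In each component of $\Sigma^c$, the blocks adjacent to $\Sigma$ are correct, and by (F3) they have a common label. All blocks of $G$ in that component have this label too. Since $G$ is connected, each component of $G^c$ has connected complement. Only adjacent blocks enter its boundary condition, so (i) follows.

For (ii), take a $3$-plus domain containing $Q^{(1)}$, with measure $\nu$. We claim that for every $\xi$ and every $F\ge0$ depending only on $Q$,
$$
\mu_Q^\xi(F)\le e^{C|\partial Q|}\mu_Q^\emptyset(F)\le e^{2C|\partial Q|}\nu(F).\tag{4.4}
$$
For the first inequality, use $U\ge0$ in the numerator. In the denominator, keep only the configurations in which the inner boundary layer of $Q$ is empty. For the second, note that $\mu_Q^\emptyset$ is $\nu$ conditioned on $\partial Q$ being empty. The constants come from (F1).

Among finitely many disjoint contours, one with the smallest hull has no other contour in its hull. Applying (P) with $i=2$ repeatedly gives
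$$
\nu(\Gamma_1,\dots,\Gamma_k\text{ are contours})\le\prod_le^{-c_0z|\Gamma_l|}.
$$
A block of $\Sigma\cap Q$ either lies in the layer within distance $K+1$ of $Q^c$, or belongs to a contour meeting that layer. Hence
$$
\nu\big(e^{|\Sigma\cap Q|}\big)\le\exp\Big(C|\partial Q|+\sum_{\Gamma\text{ meeting the layer}}e^{(1-c_0z)|\Gamma|}\Big)\le e^{C'|\partial Q|}.
$$
By (4.4) and Jensen's inequality, $\mu(|\Sigma\cap Q|)\le C|\partial Q|$. This gives (ii). ∎

## 5 The cost of a shift

Fix a vector $v$ with $|v|\le1$. Let $\partial=v\cdot\nabla$, and let $\partial_y$ be this derivative acting on the position of the particle $y$.

Call $F$ *smooth* if it is a bounded $C^1$ function, with bounded gradient, of finitely many sums $\sum_{y\in\omega^+}\psi(y)$ with $\psi\in C_c^\infty$. Put
$$
\mathsf DF=\sum_{y\in\omega^+}\partial_yF=\frac d{dt}\Big|_{t=0}F\circ\theta_{tv}.
$$

The main estimate of the paper is the following.

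**5.1 LEMMA.** *There are constants $C$ and $n_*$ with the following property. Let $n\ge n_*$ be an integer and let $\mu$ be Gibbs in $\Lambda_{4n}$. Then there is a function $\Psi_n$ of the configuration in $\Lambda_{3n+1}$ such that:*

*(a) $\mu(\mathsf DF)=\mu(F\Psi_n)$ for every smooth $F$ depending only on $\Lambda_n$;*

*(b) $\mu(\Psi_n^2)\le C$;*

*(c) $\Psi_n$ has conditional mean zero given the configuration outside $\Lambda_{3n}$, and the conditional mean of $\Psi_n$ given the configuration in $\Lambda_n$ equals that of a function of the configuration outside $\Lambda_n$.*

We first write the force as the divergence of a local stress. We then show that the bulk contribution to (2.1) vanishes, and finally estimate the surface contribution.

### 5.1 Forces and stresses

Integrating out the $-$ particles gives the $+$ particles the formal energy
$$
H=z\int h(x)\,dx,\qquad h(x)=1-\prod_{y\in\omega^+}(1-p(x-y)),\qquad p=1-e^{-U}.
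$$
Since $p$ has bounded variation, $H$ is Lipschitz in each particle position, even when there is a hard core. Identities involving its derivatives hold almost everywhere.

Let $\varphi_j=\varphi(\cdot-j)$, $j\in\mathbb Z^3$, be a smooth nonnegative partition of unity with $\varphi$ supported in $(-1,1)^3$. Define
$$
f_j=\sum_{y\in\omega^+}\big[\varphi_j(y)\,\partial_yH-\partial\varphi_j(y)\big].
$$
Suppose $\mu$ is Gibbs in $j+\Lambda_2$. Integration by parts in the particle positions gives, for smooth $F$,
$$
\mu\Big(\sum_{y\in\omega^+}\varphi_j(y)\,\partial_yF\Big)=\mu(Ff_j),\qquad\mu(f_j\mid\omega\text{ outside }j+\Lambda_2)=0 .\tag{5.1}
$$

**5.2 LEMMA.** *One has $f_j=\sum_kt_{jk}$, where $t_{jk}=-t_{kj}$, and $t_{jk}=0$ for $|j-k|>2$. The functions $t_{jk}$ are covariant under lattice translations. They depend only on the particles within distance $3$ of $j$, and are bounded by $C$ times one plus the number of these particles.*

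**Proof:** Put $H_k=z\int\varphi_kh$ and $r_{jk}=\sum_{y\in\omega^+}\varphi_j(y)\,\partial_yH_k$. Translating all particles gives
$$
\sum_jr_{jk}=z\int h\,\partial\varphi_k .
$$
With the signed measure $\pi=zh\,dx-\sum_{y\in\omega^+}\delta_y$, set
$$
t_{jk}=r_{jk}-r_{kj}+\int(\varphi_k\partial\varphi_j-\varphi_j\partial\varphi_k)\,d\pi .
$$
Since $\sum_k\varphi_k=1$, the sum over $k$ is $f_j$. The other properties follow from the supports of $\varphi$ and $p$. ∎

For $\chi\in C_c^\infty(\mathbb R^3)$, write $\chi_j=\chi(j/n)$. Define
$$
\Phi=\sum_j\chi_jf_j=\sum_jT_j,\qquad T_j=\frac12\sum_k(\chi_j-\chi_k)\,t_{jk},
$$
$$
B_j=-\frac12\sum_{|k-j|\le7}(\chi_j-\chi_k)^2f_jf_k .
$$

**5.3 LEMMA.** *If $\mu$ is Gibbs in the $2$-neighborhood of $\{j:\chi_j\neq0\}$, then $\mu(\Phi)=0$ and $\mu(\Phi^2)=\sum_j\mu(B_j)$.*

**Proof:** Let $\chi_j\ne0$. By (5.1), $f_j$ has mean zero and is orthogonal to every function of the configuration outside $j+\Lambda_2$.

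This applies to $f_k$ for $|k-j|>7$. It also applies to $\sum_{|k-j|\le7}f_k$. Indeed, by antisymmetry this sum contains only terms $t_{kl}$ with $|l-j|>7$, and hence with $|k-j|\ge6$.

Now insert $2\chi_j\chi_k=\chi_j^2+\chi_k^2-(\chi_j-\chi_k)^2$ into
$$
\mu(\Phi^2)=\sum_{|j-k|\le7}\chi_j\chi_k\,\mu(f_jf_k).
$$
The first two terms sum to zero. ∎

### 5.2 The bulk contribution

In a pure phase, the local contribution to (2.1) is
$$
q_j^\pm=\mu^\pm(B_j)-\sum_k\operatorname{Cov}_{\mu^\pm}(T_j,T_k).
$$
Each of the two terms is of order $n^{-2}$. The next lemma says that the elastic constants of a pure phase vanish.

**5.4 LEMMA.** *For each $\chi\in C_c^\infty$, one has $|q_j^\pm|\le C_\chi n^{-3}$, uniformly in $j$.*

**Proof:** Expand $\chi$ around $j/n$. By (4.1) and the $\mathbb Z^3$-invariance of $\mu^\pm$,
$$
q_j^\pm=n^{-2}\mathcal Q^\pm\big(\nabla\chi(j/n)\big)+O(n^{-3}),
$$
where $\mathcal Q^\pm$ is a quadratic form on $\mathbb R^3$ that does not depend on $\chi$, $j$ or $n$. Only $O(n^3)$ of the $q_j^\pm$ are nonzero.

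By Lemma 5.3,
$$
\sum_jq_j^\pm=\mu^\pm(\Phi^2)-\operatorname{Var}_{\mu^\pm}(\Phi)=0 .
$$
Divide by $n$ and let $n\to\infty$. This gives $\int\mathcal Q^\pm(\nabla\chi)=0$ for every $\chi\in C_c^\infty$. Applying this to $\chi(x)\cos(k\cdot x)$, with $|k|\to\infty$ in a fixed direction, shows that $\mathcal Q^\pm=0$. ∎

### 5.3 The surface contribution

**Proof of Lemma 5.1:** Fix $\chi$ equal to $1$ on $[-\frac32,\frac32]^3$ and supported in $[-2,2]^3$. Let $Q$ be $\Lambda_{3n}\setminus\Lambda_n$ with the blocks $(k,0,0)$, $k\ge0$, removed. The removal makes $Q^c$ connected, and $|\partial Q|\le Cn^2$. Take $G$ and $\mathcal G$ from Lemma 4.2, and define
$$
\Psi_n=\mu(\Phi\mid\mathcal G).
$$
By the Gibbs property, $\Psi_n$ depends only on $\Lambda_{3n+1}$.

For large $n$, $\sum_j\chi_j\varphi_j=1$ on $\Lambda_n$. So (5.1) gives $\mu(\mathsf DF)=\mu(F\Phi)$ for the functions $F$ in (a). The $\sigma$-field $\mathcal G$ contains the configuration in $\Lambda_n$, which proves (a).

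It also contains the configuration outside $\Lambda_{3n}$, so (5.1) gives the first part of (c). The second part holds because $\Phi=\sum_jT_j$ does not depend on the configuration in $\Lambda_n$.

By (2.1) and Lemma 5.3,
$$
\mu(\Psi_n^2)=\sum_j\mu(q_j),\qquad q_j:=\mu(B_j\mid\mathcal G)-\sum_k\operatorname{Cov}(T_j,T_k\mid\mathcal G).\tag{5.2}
$$
Both $q_j$ and $q_j^\pm$ vanish unless $\frac32n-7\le|j|\le2n+7$. From now on, $j$ is in this range.

Let $d_j=\operatorname{dist}(j,G)$. Let $\varsigma(j)$ be the sign of the component of $G^c$ containing $j$, with $\varsigma(j)=+$ for $j\in G$. Let $N_j$ be one plus the number of particles in $G$ within distance $11$ of $j$. We claim that
$$
|q_j-q_j^{\varsigma(j)}|\le Cn^{-2}e^{-cd_j}N_j\sum_ke^{-c|j-k|}N_k .\tag{5.3}
$$

The functions $nT_j$ and $n^2B_j$ are local, with at most linear and quadratic growth in the particle numbers. By Lemma 4.2(i) and (4.1),
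$$
|\operatorname{Cov}(T_j,T_k\mid\mathcal G)|\le Cn^{-2}N_jN_ke^{-c|j-k|}.
$$
The same bound holds under $\mu^\pm$, without the factors $N_jN_k$. These bounds prove (5.3) when $d_j$ is bounded by a constant. For larger $d_j$, they handle the terms with $|k-j|>d_j/2$.

For the remaining terms, apply (4.2) to $B_j$, $T_j$, $T_k$ and $T_jT_k$. Their supports lie in the component containing $j$, at distance at least $d_j/3$ from $G$. There are $O(d_j^3)$ such terms, each with an error at most $Cn^{-2}e^{-cd_j}$. This proves (5.3).

Next, given all the labels $\sigma^2$, the particle number in a block of $\Lambda_{4n}$ has uniformly bounded second moment. For a nonzero label, the number itself is bounded. The label $0$ includes the empty block, so by (F1) it has probability at least $e^{-2z}$ given everything outside the block. Conditioning on it therefore increases moments by at most the factor $e^{2z}$.

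The variables $d_j$ are functions of the labels. Hence (5.2), (5.3) and Lemma 5.4 yield
$$
\mu(\Psi_n^2)\le C+Cn^{-2}\,\mu\Big(\sum_je^{-cd_j}\Big).
$$
For each $j$ in the sum, the nearest blocks of $G$ lie in $Q^{(1)}$. So $\sum_je^{-cd_j}\le C(|G\cap Q|+|\partial Q|)$. By Lemma 4.2(ii), the expectation of this is at most $Cn^2$. This proves (b). ∎

## 6 Proofs of the theorems

### 6.1 Proof of Theorem 2.2

Given $\omega^+$, the $-$ particles in $\Lambda_L$ form a Poisson process with intensity $c_-$. Averaging over them replaces $F$ by a function of $\omega^+$ in $\Lambda_{m+1}$. This operation commutes with translations and does not increase $\|F\|_\infty$. By approximation, we may therefore assume that $F$ is smooth and depends only on $\Lambda_{m+2}$.

Let $n_0$ be the smallest integer that is at least $\max(n_*,2m+3)$, and put $n_k=4^kn_0$. Let $M$ be the number of indices $k\ge0$ with $4n_k\le L$. For $L\ge Cm$ we have $M\ge c\log(L/m)$.

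The functions $\Psi_{n_k}$ are orthogonal. Indeed, if $k<l$, then $\Psi_{n_k}$ depends only on $\Lambda_{n_l}$. By the second part of (c), we may replace $\Psi_{n_l}$ in $\mu(\Psi_{n_k}\Psi_{n_l})$ by a function of the configuration outside $\Lambda_{n_l}$. The result is zero by the first part of (c) for $n_k$.

Write $a=|a|v$ and $F_t=F\circ\theta_{tv}$, for $0\le t\le|a|$. Each $F_t$ depends only on $\Lambda_{n_0}$. By (a), (b) and orthogonality,
$$
\Big|\frac d{dt}\mu(F_t)\Big|=\Big|\mu\Big(F_t\,\frac1M\sum_{k<M}\Psi_{n_k}\Big)\Big|\le\frac{C\|F\|_\infty}{\sqrt M}.
$$
Integration in $t$ completes the proof. ∎

### 6.2 Proof of Theorem 2.1

Let $\mu$ be a Gibbs state. Letting $L\to\infty$ in Theorem 2.2 shows that $\mu$ is translation invariant. In particular, this applies to $\mu^\pm$.

Apply Lemma 4.2 with $Q=\Lambda_n$, and define $d_j$ and $\varsigma(j)$ as above. For a bounded local function $F$, (4.2) gives
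$$
\big|\mu(F\circ\theta_{-j}\mid\mathcal G)-\mu^{\varsigma(j)}(F)\big|\le C_Fe^{-cd_j}.
$$
Take expectations and average over the blocks $j$ of $\Lambda_n$. By translation invariance and Lemma 4.2(ii),
$$
|\mu(F)-\alpha_n\mu^+(F)-(1-\alpha_n)\mu^-(F)|\le C_F/n .
$$
Here $\alpha_n$ is the average of the probabilities $\mu(\varsigma(j)=+)$, and does not depend on $F$. Passing to a subsequence along which $\alpha_n$ converges proves the theorem. ∎

### 6.3 Proof of Theorem 2.3

For (i), apply Theorem 2.2 to the bounded local function $c_+(x)$, in the cube of side $L$ centered at $x$. This gives the bound for $|x-y|\le1$, and the triangle inequality gives the rest.

For (ii), put $L=g^{-1/5}$ and condition on the configuration outside $x+\Lambda_L$. In this cube, $|gy_3|\le2g^{4/5}$, and the volume is $8g^{-3/5}$. The conditional law has density proportional to $\exp(-g\sum_{y\in\omega^+}y_3)$ with respect to the measure with zero field and the same boundary condition.

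By (F1), the two measures are within $Cg^{1/5}$ in total variation. The activity in the cube is $z(1+O(g^{4/5}))$. So (i) gives the assertion for $|x-y|<L/2$. For larger distances it is trivial, since the density is at most $2z$. ∎

## 7 The width problem

Theorem 2.3 bounds the width of an interface from below. Capillary wave theory predicts a matching upper bound for flat boundary conditions, and a Gaussian limit for the height with stiffness equal to the surface tension. We do not prove either statement.

The dimension enters in the last step of Section 5. In dimension $d$, the same computation gives $\mu(\Psi_n^2)\le Cn^{d-3}$. For $d\ge4$ this allows a localized interface, as the effective model suggests it should.

For a fixed potential, we have not treated activities close to the critical one. Regime (B) reaches every $\lambda>e$, but $\varepsilon_0$ depends on $\lambda$.

Finally, Section 5 does not use the symmetry between the two phases, since the elastic constants vanish in each phase separately. The symmetry and the FKG inequality enter only through Lemmas 4.1 and 4.2. The natural next case is the liquid–vapor model of Lebowitz, Mazel and Presutti [4], where the analogues of these lemmas would have to come from Pirogov–Sinai theory [3, 20].
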